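\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\STOP}{\mathrm{STOP}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SOr}{\mathrm{SO}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sL}{\mathcal L}
\newcommand{\smin}{\smallsetminus}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\sign}{sign}

\title[Rational Pontryagin classes in dimension four]{Rational Pontryagin classes of Euclidean bundles in dimension four}
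\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euler class and the Pontryagin classes of oriented bundles with fiber $\RR^4$ satisfy no polynomial relation in rational cohomology. Hence the vanishing relations known from vector bundles fail for Euclidean bundles in every fiber dimension $\ge4$ and in every degree. In fiber dimensions $\le 3$ they are known to hold. The main step is to show that every smooth bundle of homology $3$-spheres over a closed manifold bounds a bundle of contractible topological $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Cohomology has rational coefficients throughout. For an oriented vector bundle of rank $2n$, the Euler class and the Pontryagin classes are tied together by
\begin{equation}\label{eqn-rel}
p_n=e^2,\qquad p_{n+k}=0\quad\text{for all }k>0 .
\end{equation}
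Write $\TOP(m)$ for the homeomorphism group of $\RR^m$, write $\STOP(m)$ for its orientation preserving subgroup, and let $\TOP$ be the stable group. Since $B\Or\to B\TOP$ is a rational equivalence \cite{KS}, the classes $p_j$ are defined for all bundles with fiber $\RR^m$. So is $e$, in the oriented case. One can therefore ask whether \eqref{eqn-rel} holds for such bundles.

Weiss \cite[Thm.~1.1.1]{Weiss} discovered that it does not: $p_{n+k}$ is nonzero in $H^*(B\TOP(2n))$ if $n\ge 83$ and $k<5n/4-11$. Galatius and Randal-Williams \cite{GRW1} then showed that there are no relations at all when $2n\ge6$. Krannich and Kupers \cite{KK1} showed that for $m\ge6$ each $p_j$ is nonzero on some $\RR^m$-bundle over a sphere. Fiber dimensions $4$ and $5$ were left open (see remark~\ref{rem-GRW}). We settle them.

\begin{thm}\label{thm-main}
For every $n\ge2$ the homomorphism
\[ \QQ[e,p_1,p_2,\dots]\longrightarrow H^*(B\STOP(2n)) \]
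is injective. More precisely, a nonzero homogeneous polynomial of cohomological degree $2N$ has a nonzero value on some oriented bundle with fiber $\RR^{2n}$ over $\CP^N$.
\end{thm}

\begin{cor}\label{cor-main}
The classes $p_1,p_2,\dots$ are algebraically independent in $H^*(B\TOP(m))$ if and only if $m\ge4$. Each of the relations \eqref{eqn-rel} fails in $H^*(B\STOP(2n))$ if $n\ge2$, and each of them holds if $n=1$.
\end{cor}

\begin{proof}
For $m\ge4$, take $n=2$ in the theorem and add trivial line bundles. The failure of \eqref{eqn-rel} for $n\ge 2$ is a special case of the theorem. For $m\le3$ the map $B\Or(m)\to B\TOP(m)$ is a weak equivalence \cite[Essay V]{KS}, \cite{Hatcher}.
\end{proof}

\begin{expl}\label{expl-237}
Let $t$ generate $H^2(\CP^6;\ZZ)$. There is an oriented $\RR^4$-bundle over $\CP^6$ with
\[ e=42\,t^2,\qquad p_1=-83\,t^2,\qquad p_2=2916\,t^4,\qquad p_3=-\tfrac{1661760}{31}\,t^6 . \]
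Its restriction to $\CP^4$ has $p_2-e^2=1152\,t^4$. The numbers are obtained in remark~\ref{rem-237}.
\end{expl}

The formulation in terms of bundles of closed manifolds, \cite[Thm.~1.1.4]{Weiss}, also extends to the whole range.

\begin{thm}\label{thm-geom}
Let $n\ge2$ and $4k>2n$, and let $\lambda\colon H^{4k}(B\TOP)\to\QQ$ be linear. There exist an integer $q>0$ and a fiber bundle $E\to M$ such that
\begin{itemize}
\item $M$ is a closed smooth stably parallelized manifold of dimension $4k-2n$;
\item the fiber is a closed oriented topological $2n$-manifold;
\item $\langle c(TE),[E]\rangle=q\lambda(c)$ for all $c\in H^{4k}(B\TOP)$.
\end{itemize}
In particular $E$ can have nonzero signature while all its decomposable Pontryagin numbers vanish.
\end{thm}

Neither $M$ nor the fiber is claimed to be connected. Both theorems rest on the following statement, in which \emph{homology sphere} is meant integrally.

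\begin{thm}\label{thm-fill}
Let $Y\to B$ be a smooth fiber bundle over a closed smooth manifold whose fiber is a homology $3$-sphere. Then $Y$ is the fiberwise boundary of a fiber bundle $W\to B$ whose fibers are compact contractible topological $4$-manifolds.
\end{thm}

\begin{rem}\label{rem-GRW}
In dimensions $4$ and $5$, Galatius and Randal-Williams prove algebraic independence in the ring $H^*(B\TOP(m);\ZZ)\otimes\QQ$; see \cite{GRW1}. Their classes are detected on classifying spaces of finite cyclic groups. To pass to rational cohomology they need a finiteness theorem for $B\TOP(m)$, which they have only for $m\ge 6$. They point out that they cannot exclude the vanishing of $e^2-p_2$ on all $\RR^4$-bundles over closed $8$-manifolds. Example~\ref{expl-237} excludes it. Our proof uses no finiteness theorem and no embedding calculus, so it is also a new proof for $2n\ge6$.
\end{rem}

\begin{rem}
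For $B$ a point, theorem~\ref{thm-fill} is due to Freedman \cite{Fr}. Its analogue in high dimensions follows from the ``Alexander trick for homology spheres'', which says that the space of contractible fillings is contractible. That was proved in \cite{GRW2} for fillings of dimension $\ge6$, and in \cite{KK2} for dimension $5$. The authors of \cite{GRW2} name dimension $4$ as their motivation and note that their methods do not reach it. We prove existence of fillings in families, and make no claim about uniqueness.
\end{rem}

\subsection{Overview}
Section~\ref{sec-tower} concerns a single homology sphere $\Sigma$. It shows how a nested sequence of $2$-handles, supported near a graph in $\Sigma$, produces a contractible filling. Graphs in a $3$-manifold can be made disjoint, and the construction still works when several disjoint graphs are used at once. Section~\ref{sec-fill} exploits this to prove theorem~\ref{thm-fill}. Section~\ref{sec-circle} applies that theorem to circle actions on homology spheres and proves theorems~\ref{thm-main} and~\ref{thm-geom}. Section~\ref{sec-homotopy} shows that $p_2$ is nonzero on $\pi_8(B\TOP(4))$, and states what remains open.

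\subsection{Debts}
Computing the Hirzebruch classes at a cone point from a group action, by localization and the family signature theorem, is the method of \cite{GRW1}. We use the circle where they use cyclic groups. Allowing several disjoint sets of surgery data at once is a standard device of parametrized surgery; the closest instance is the second proof in \cite{GRW2}. The discs of lemma~\ref{lem-step} are a version of the contraction of capped surfaces \cite{FQ}, and their infinite iteration is modeled on Casson's construction \cite{Casson}.

\section{Nested handles on a homology sphere}\label{sec-tower}

\subsection{Tools from four-dimensional topology}
We use the following known results.
\begin{itemize}
\item[(T1)] Every homology $3$-sphere bounds a compact contractible topological $4$-manifold \cite[Thm.~1.4$'$]{Fr}.
\item[(T2)] A compact simply connected $4$-manifold with boundary $S^3$ and Euler characteristic $1$ is homeomorphic to $D^4$. This is \cite[Thm.~1.6]{Fr} together with the Schoenflies theorem \cite{Brown}. By the Alexander trick, a bundle of such manifolds over a finite complex, with trivialized boundary bundle, is trivial relative to the boundary.
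\item[(T3)] (Cellularity criterion; \cite[Thm.~1.11]{Fr}, \cite{Rep}.) Let $K$ be a compact subset of a topological $4$-manifold without boundary. Suppose that each neighborhood $U$ of $K$ contains a neighborhood $U'$ of $K$ such that $U'\to U$ is nullhomotopic and every loop in $U'\smin K$ is nullhomotopic in $U\smin K$. Then each neighborhood of $K$ contains a topological $4$-disc which has $K$ in its interior. By shrinking the disc radially we may assume that its boundary is bicollared.
\item[(T4)] (Isotopy extension; \cite[Thm.~5.1]{EK}, \cite{Sieb}.) Let $\Delta$ be a compact topological manifold, $U\subset\Delta$ an open set containing $\partial\Delta$, and $V\subset U$ a compact set. Every open embedding $f\colon U\to\Delta$ which fixes $\partial\Delta$ and is close enough to the inclusion agrees on $V$ with a homeomorphism of $\Delta$ that depends continuously on $f$.
\end{itemize}

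\subsection{Shrinking a system of 2-handles}
Let $\Sigma$ be a homology $3$-sphere, so that $G=\pi_1\Sigma$ is a finitely generated perfect group. Let $H\subset\Sigma$ be a smooth handlebody which \emph{carries} $G$, meaning that $\pi_1H\to G$ is onto. Call a link in $\intr H$ \emph{ample} if its components normally generate $G$.

A $2$-handle $D^2\times D^2$ is attached along $\partial D^2\times D^2$. Its \emph{belt circle} is $0\times\partial D^2$.

\begin{lem}\label{lem-step}
Let $P$ be obtained from $H\times[0,1]$ by attaching $2$-handles along $L\times1$, where $L$ is an ample framed link. There is a finite union $D\subset P$ of disjoint, smoothly and neatly embedded $2$-discs, with boundary $L'\times0$ for a link $L'\subset\intr H$, such that
\begin{itemize}
\item[(a)] $L'$ is ample;
\item[(b)] each component of $D$ represents zero in $H_2(P,H\times0;\ZZ)$;
\item[(c)] the belt circle of each $2$-handle of $P$ is nullhomotopic in $P\smin D$.
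\end{itemize}
\end{lem}

\begin{proof}
Choose generators $g_1,\dots,g_r$ of $G$, each conjugate to the class of a component of $L$. The commutators $[g_a,g_b]$ with $a<b$ normally generate $[G,G]=G$. We make one disc for each pair $\nu=(a,b)$.

Take parallel copies $\delta_\nu,\delta'_\nu$ of the cores of the handles belonging to $g_a$ and $g_b$. These have the form $D^2\times y$ with $y\in\intr D^2$, and we use a different point $y$ for each copy. Extend them vertically down to $H\times0$. Join their boundaries by an arc $\alpha_\nu$ in $\intr H\times0$. Since $H$ carries $G$, the arc can be chosen so that the two loops of the graph $\partial\delta_\nu\cup\alpha_\nu\cup\partial\delta'_\nu$ represent $g_a$ and $g_b$, up to simultaneous conjugation. By general position these graphs are embedded and pairwise disjoint.

Let $Q_\nu$ be a thin regular neighborhood of $\delta_\nu\cup\alpha_\nu\cup\delta'_\nu$ in $P$. It is a boundary connected sum of two copies of $D^2\times D^2$, hence a $4$-disc. It meets $\partial P$ in a genus two handlebody $J_\nu\subset H\times0$, the boundary connected sum of the two solid tori $\partial D^2\times D^2$. So $J_\nu$ is standardly embedded in $\partial Q_\nu\cong S^3$. That is, $J_\nu$ is a thickening $F\times[-1,1]$ of a pair of pants $F$ in an equatorial $2$-sphere.

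Draw a generic closed curve in $F$ which represents the commutator of the two loops, and choose its crossings so that the diagram is descending. This gives a knot $\gamma_\nu\subset\intr J_\nu$ which is unknotted in $\partial Q_\nu$, is nullhomologous in $J_\nu$, and represents a conjugate of $[g_a,g_b]$ in $G$. Let $D_\nu\subset Q_\nu$ be the standard unknotted disc bounded by $\gamma_\nu$, and put $D=\bigcup_\nu D_\nu$.

Property (a) is clear. Property (b) holds because $H_2(Q_\nu,J_\nu;\ZZ)\cong H_1(J_\nu;\ZZ)$, so that $D_\nu$ is already zero there.

For (c), note that $\pi_1(Q_\nu\smin D_\nu)\cong\ZZ$, and that the class of a loop in $\partial Q_\nu\smin\gamma_\nu$ is its linking number with $\gamma_\nu$. Since $\gamma_\nu$ is nullhomologous in $J_\nu$, every loop in $\partial Q_\nu\smin J_\nu$ is nullhomotopic in $Q_\nu\smin D_\nu$. Now a belt circle bounds the cocore $0\times D^2$ of its handle. The cocore meets $\bigcup_\nu Q_\nu$ in finitely many disjoint small discs, each with boundary in some $\partial Q_\nu\smin J_\nu$. Replace each small disc by a nullhomotopy of its boundary in $Q_\nu\smin D_\nu$. The result is a nullhomotopy of the belt circle in $P\smin D$.
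\end{proof}

\subsection{Towers}
Put $\ep_j=2^{-j}$.

\begin{defn}\label{defn-tower}
A \emph{tower} on $H$ is a sequence $h_0,h_1,\dots$, where $h_j$ is a union of $2$-handles attached to $H\times[0,\ep_j]$ along an ample framed link at level $\ep_j$, obtained in the following way. Choose any such $h_0$. Given $h_j$, apply lemma~\ref{lem-step} to
\[ P_j=(H\times[\ep_{j+1},\ep_j])\cup h_j , \]
and let $h_{j+1}\subset P_j$ be a closed tubular neighborhood of the resulting discs. Take it so thin that it meets $\partial P_j$ only in $\intr H\times\ep_{j+1}$ and misses the nullhomotopies in (c).
\end{defn}

Now let $(H_i)_{i\in I}$ be a nonempty finite family of \emph{disjoint} handlebodies in $\Sigma$. Suppose that each carries $G$ and is equipped with a tower $(h_{i,j})_{j\ge0}$. The towers are chosen independently of one another, and the $H_i$ may be linked in any way. Put
\begin{equation}\label{eqn-R}
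R^j=(\Sigma\times[0,\ep_j])\cup\bigcup_{i\in I}h_{i,j}.
\end{equation}
This is a compact $4$-manifold with boundary $\Sigma\sqcup\partial_+R^j$, where $\Sigma$ stands for $\Sigma\times0$. It is simply connected because the attaching links are ample. We have $R^{j+1}\subset R^j\smin\partial_+R^j$.

\begin{prop}\label{prop-sphere}
For every $j$ there exist $j'>j$ and a compact topological $4$-manifold $V$ with
\[ R^{j'}\subset V\subset R^j\smin\partial_+R^j \]
such that $\partial V=\Sigma\sqcup S$ for a bicollared $3$-sphere $S$, and $V\cup_SD^4$ is contractible.
\end{prop}

\begin{proof}
Let $Z=\bigcap_jR^j$. We first show that $R^j\smin Z$ is simply connected for all $j$. For $l>j$ let $C^{j,l}$ be the closure of $R^j\smin R^l$. Gluing the handles $h_{i,l}$ back into $C^{j,l}$ amounts to attaching $2$-handles along their belt circles. The result is $R^j$ with a collar on $\Sigma$ removed, which is simply connected. Hence $C^{j,l}$ is connected, and its fundamental group is normally generated by the belt circles of the $h_{i,l}$. By lemma~\ref{lem-step}(c) these circles are nullhomotopic in $C^{l,l+1}$. Therefore $C^{j,l}\to C^{j,l+1}$ is trivial on $\pi_1$. Every compact subset of $R^j\smin Z$ lies in some $C^{j,l}$, and the claim follows.

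By (T1) choose a compact contractible $\Delta$ with boundary $\Sigma$. Put
\[ \hat R^j=\Delta\cup_\Sigma R^j,\qquad \hat Z=\Delta\cup_\Sigma Z . \]
The manifold $\hat R^j$ is obtained from a contractible one by attaching $2$-handles, so it is homotopy equivalent to a wedge of $2$-spheres. By lemma~\ref{lem-step}(b) the inclusion $\hat R^{j+1}\to\hat R^j$ is zero on $H_2(-;\ZZ)$. So it is nullhomotopic. The $\hat R^j$ form a neighborhood basis of $\hat Z$, and $\hat R^j\smin\hat Z=R^j\smin Z$ is simply connected. Thus (T3) applies to $\hat Z\subset\intr\hat R^0$.

We obtain a $4$-disc $Q\subset\intr\hat R^j$ with bicollared boundary $S$ and with $\hat Z\subset\intr Q$. By compactness $\hat R^{j'}\subset\intr Q$ for some $j'>j$. Let $V=Q\smin\intr\Delta$.

By van Kampen's theorem for $Q=\Delta\cup_\Sigma V$, the image of $G$ normally generates $\pi_1V$. This image is trivial, because $\Sigma\to V$ factors through $R^{j'}$. So $V$ is simply connected. By excision $H_*(V,\Sigma;\ZZ)=H_*(Q,\Delta;\ZZ)=0$. Hence $V$ has the integral homology of $S^3$, and $H_3$ is generated by either boundary component. It follows that $V\cup_SD^4$ is contractible.
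\end{proof}

\section{Bundles of homology spheres}\label{sec-fill}
In this section $Y\to B$ is as in theorem~\ref{thm-fill}. We may assume that $B$ is connected. Let $\Sigma$ be the fiber and let $d=\dim B$.

\subsection{Disjoint handlebodies}
One cannot expect to choose a handlebody in every fiber in a continuous way. We choose several instead, each defined over a part of $B$.

\begin{lem}\label{lem-cover}
There are finitely many compact sets $K_i\subset B$ whose interiors cover $B$, smooth trivializations $\psi_i\colon O_i\times\Sigma\to Y|O_i$ over open sets $O_i\supset K_i$, and handlebodies $H_i\subset\Sigma$ carrying $\pi_1\Sigma$, such that the sets $\psi_i(K_i\times H_i)$ are pairwise disjoint.
\end{lem}

\begin{proof}
By compactness it is enough to find connected graphs $\Gamma_i$ with smooth edges in place of the $H_i$, and then to thicken them slightly. Cover $B$ by finitely many compact sets, each inside a trivializing open set, and treat these one at a time. Let $K\subset O$ be the next one, with trivialization $\psi$.

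Let $A\subset O\times\Sigma$ be the preimage under $\psi$ of the sets $\psi_i(K_i\times\Gamma_i)$ already constructed. It is closed. It is contained in finitely many images of smooth maps $O'\times[0,1]\to O\times\Sigma$ over $O$, with $O'\subset O$ open. Therefore the set
\[ A'=\{(y_0,\dots,y_d)\in\Sigma^{d+1}\mid \text{for some $b\in O$, all $(b,y_\nu)$ lie in $A$}\} \]
is contained in finitely many smooth images of manifolds of dimension $d+(d+1)$.

By general position there are disjoint connected graphs $\Gamma'_0,\dots,\Gamma'_d$ in $\Sigma$, each carrying $\pi_1\Sigma$. Their product has dimension $d+1$, and
\[ (2d+1)+(d+1)<3(d+1). \]
By parametric transversality we can move each $\Gamma'_\nu$ by its own small diffeomorphism of $\Sigma$, keeping the graphs disjoint, so that the product misses $A'$. This means that the open sets
\[ O'_\nu=\{b\in O\mid (b\times\Gamma'_\nu)\cap A=\emptyset\},\qquad \nu=0,\dots,d, \]
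cover $O$. Choose compact sets $K'_\nu\subset O'_\nu$ whose interiors cover $K$, and add the triples $(K'_\nu,\psi,\Gamma'_\nu)$ to the list.
\end{proof}

\subsection{Filling one simplex at a time}

\begin{proof}[Proof of theorem~\ref{thm-fill}]
Take the data of lemma~\ref{lem-cover} and choose a tower on each $H_i$, once and for all. Triangulate $B$ so finely that for every closed simplex $\sigma$ the set
\[ I(\sigma)=\{i\mid\sigma\subset K_i\} \]
is nonempty. For $b\in\sigma$, the maps $\psi_i(b,-)$ embed the handlebodies $H_i$, $i\in I(\sigma)$, disjointly in the fiber $Y_b$. Formula \eqref{eqn-R}, applied in each fiber, gives a nested sequence of bundles $R^j_\sigma\to\sigma$ containing $Y|\sigma$. If $\tau$ is a face of $\sigma$ then $I(\sigma)\subset I(\tau)$, and so
\begin{equation}\label{eqn-face}
R^j_\sigma|\tau\;\subset\;R^j_\tau .
\end{equation}

Since $\sigma$ is contractible, smooth isotopy extension provides a trivialization of $Y|\sigma$ in which the embeddings of all the $H_i$, $i\in I(\sigma)$, are constant. This trivializes the bundles $R^j_\sigma$ for all $j$ simultaneously, so we can apply proposition~\ref{prop-sphere} to one fiber. There are only finitely many simplices. We can therefore choose, in turn, integers $0=j_0<j_1<\dots<j_{d+1}$ and for every $q$-simplex $\sigma$ a manifold $V_\sigma$ as in the proposition, with
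\begin{equation}\label{eqn-sandwich}
R^{j_{q+1}}_\sigma\;\subset\;\sigma\times V_\sigma\;\subset\;R^{j_q}_\sigma\smin\partial_+R^{j_q}_\sigma .
\end{equation}
Write $S_\sigma$ for the spherical boundary component of $V_\sigma$, and $\Delta_\sigma=V_\sigma\cup_{S_\sigma}D^4$.

We construct $W$ by induction over the skeleta. Along with it we construct, for each $q$-simplex $\sigma$, a fiberwise embedding
\[ \varphi_\sigma\colon R^{j_{q+1}}_\sigma\longrightarrow W|\sigma \]
which is the identity on $Y|\sigma$. We require that for each face $\tau$ of $\sigma$, the restriction of $\varphi_\sigma$ over $\tau$ be a restriction of $\varphi_\tau$. This makes sense by \eqref{eqn-face}.

Suppose that this has been done over the $(q-1)$-skeleton, and let $\sigma$ be a $q$-simplex. For each proper face $\tau$, the domain of $\varphi_\tau$ contains $R^{j_q}_\sigma|\tau$. By the compatibility requirement these restrictions fit together to a fiberwise embedding
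\[ \varphi\colon R^{j_q}_\sigma|\partial\sigma\longrightarrow W|\partial\sigma . \]
By \eqref{eqn-sandwich} it is defined on a neighborhood of $\partial\sigma\times V_\sigma$. By (T4), the closure of the complement of $\varphi(\partial\sigma\times V_\sigma)$ in $W|\partial\sigma$ is a fiber bundle over $\partial\sigma$. Its boundary bundle is identified with $\partial\sigma\times S_\sigma$.

Let $C$ be a fiber of this bundle. Then $V_\sigma\cup_{S_\sigma}C$ is a fiber of $W$, hence contractible. By van Kampen's theorem $C$ is simply connected. Since $V_\sigma$ and $S_\sigma$ have Euler characteristic $0$, the Euler characteristic of $C$ is $1$. By (T2) the bundle is isomorphic to $\partial\sigma\times D^4$ relative to its boundary. In other words, the restriction of $\varphi$ to $\partial\sigma\times V_\sigma$ extends to a bundle isomorphism
\[ \partial\sigma\times\Delta_\sigma\;\cong\;W|\partial\sigma . \]
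Use it to attach the trivial bundle $\sigma\times\Delta_\sigma$. This extends $W$ over $\sigma$, with boundary $Y|\sigma$. Let $\varphi_\sigma$ be the inclusion $R^{j_{q+1}}_\sigma\subset\sigma\times V_\sigma\subset\sigma\times\Delta_\sigma$. It agrees with $\varphi$ over $\partial\sigma$, which completes the induction.
\end{proof}

\section{Circle actions}\label{sec-circle}

\subsection{Preview}
A circle action on a homology $3$-sphere determines a smooth bundle over $\CP^N$. Theorem~\ref{thm-fill} fills it with contractible manifolds, and the vertical tangent bundle of the filling gives an $\RR^4$-bundle $\xi$ over $\CP^N$. We know very little about the filling. But if the action also extends over a smooth $4$-manifold, we can glue the two together, and the signature theorem determines the characteristic classes of $\xi$. Surgery on orbits then provides actions which depend on arbitrarily many parameters.

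We work with the Hirzebruch classes $\sL=1+\sL_1+\sL_2+\cdots$ associated with
\[ \beta(x)=x\coth x=\sum_{k\ge0}\beta_kx^{2k}. \]
All $\beta_k$ are nonzero, and the $\sL_k$ are polynomial generators of $H^*(B\TOP)$. The signature theorem holds for closed oriented topological manifolds \cite{KS}, \cite{FQ}. We identify microbundles with Euclidean bundles \cite{Kister}.

\subsection{Localization}
Call $X$ a \emph{circle manifold} if it is a compact oriented smooth $4$-manifold with a smooth $S^1$-action, its boundary is a homology sphere, and it has finitely many fixed points, all in the interior. At a fixed point $x$ there is an oriented isomorphism $T_xX\cong\CC^2$ under which $z\in S^1$ acts by $(z^{u_x},z^{v_x})$, for nonzero integers $u_x,v_x$. Put
\[ \rho(X)=\sum_x\frac1{u_xv_x},\qquad \eta(X)=\sum_x\coth(u_xt)\coth(v_xt)-\sign(X). \]
Here $\eta(X)$ is a Laurent series in $t$. (It is a form of the equivariant eta invariant of the boundary \cite{APS}, but we do not need this.)

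Fix $N\ge2$. For an $S^1$-space $T$ write $E_T=S^{2N+1}\times_{S^1}T$, a bundle over $\CP^N$. Let $t\in H^2(\CP^N)$ be the Euler class of $E_\CC$. In degrees $\le2N$ we identify $H^*(\CP^N)$ with $\QQ[t]$, and division by $t$ is understood in that sense.

\begin{prop}\label{prop-local}
Let $X$ be a circle manifold. Then $\rho(X)\ne0$, and there is an oriented $\RR^4$-bundle $\xi$ over $\CP^N$ with
\[ e(\xi)=\frac{t^2}{\rho(X)},\qquad \sL(\xi)=\frac{t^2\,\eta(X)}{\rho(X)}\mod t^{N+1}. \]
There is also a bundle $\pi\colon E\to\CP^N$ of closed oriented topological $4$-manifolds, with vertical tangent bundle $T^v$, such that
\begin{equation}\label{eqn-kappa}
\pi_!\,c(T^v)=\sum_x\frac{c(E_{T_xX})}{u_xv_x\,t^2}-\frac{c(\xi)}{e(\xi)}
\end{equation}
for all $c\in H^{4k}(B\TOP)$ with $4\le4k\le2N$.
\end{prop}

\begin{proof}
By theorem~\ref{thm-fill} there is a bundle $W\to\CP^N$ of compact contractible manifolds with boundary $E_{\partial X}$. Orient its fibers compatibly with $\partial X$. Their interiors are contractible, so there is a section $s$ in the interior of $W$. Let $\xi$ be the pullback of the vertical tangent bundle along $s$. Put
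\[ E=E_X\cup_{E_{\partial X}}(-W). \]
The fibers of $\pi\colon E\to\CP^N$ have signature $\sign(X)$. Each fixed point $x$ gives a further section $s_x$ of $\pi$.

Let $X^\circ$ be $X$ with small invariant open discs about the fixed points removed. The action on $X^\circ$ has finite stabilizers. So in degrees $\le2N$ the cohomology of $E_{X^\circ}$ is that of the $3$-dimensional space $X^\circ/S^1$. Hence for $4\le j\le2N$, every $\alpha\in H^j(E)$ lifts to $H^j(E,E_{X^\circ})$.

By excision this relative group is a direct sum, with one summand for each disc bundle and one for $(-W,E_{\partial X})$. Each of these pairs has fibers with the cohomology of $(D^4,S^3)$, and so has a Thom isomorphism. The Thom classes pull back along the sections to the Euler classes $u_xv_xt^2$ and $-e(\xi)$, respectively. Let $\alpha_x,\alpha_W\in H^{j-4}(\CP^N)$ be the components of the lift of $\alpha$. Then
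\[ \pi_!\alpha=\sum_x\alpha_x+\alpha_W,\qquad s_x^*\alpha=u_xv_xt^2\,\alpha_x,\qquad s^*\alpha=-e(\xi)\,\alpha_W . \]
Taking $\alpha=\pi^*t^2$ shows that $e(\xi)\ne0$. Therefore, for all $\alpha$ in the stated degrees,
\[ \pi_!\alpha=\sum_x\frac{s_x^*\alpha}{u_xv_x\,t^2}-\frac{s^*\alpha}{e(\xi)} . \]
This gives \eqref{eqn-kappa}. For $\alpha=\pi^*t^2$ the left side is zero, and we get $\rho(X)=t^2/e(\xi)$.

It remains to compute $\pi_!\sL(T^v)$. For $0\le j\le N$ the base $\CP^j$ is simply connected, so the closed manifold $E|\CP^j$ has signature $\sign(\CP^j)\sign(X)$ by \cite{CHS}. The signature theorem turns this into
\[ \big\langle\,\sL(T\CP^j)\cdot\big(\pi_!\sL(T^v)-\sign(X)\big),\,[\CP^j]\,\big\rangle=0 . \]
By induction on $j$ it follows that $\pi_!\sL(T^v)=\sign(X)$. Now use \eqref{eqn-kappa} for $c=\sL_k$, together with $\sL(E_{T_xX})=\beta(u_xt)\beta(v_xt)$. This gives the formula for $\sL(\xi)$ in positive degrees. In degree $0$ both sides are $1$.
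\end{proof}

\subsection{Surgery on orbits}
Let $X$ be a circle manifold and let $f,g$ be coprime positive integers. An orbit in $\partial X$ has \emph{type} $(f,g)$ if it is the core of an invariant solid torus $S^1\times D^2$, parametrized in an orientation preserving way, such that
\[ z\cdot(w_1,w_2)=(z^fw_1,z^gw_2) \]
and $S^1\times1$ has linking number $0$ with the core. The other orbits in this solid torus are free, and any two of them have linking number $fg$. So they have type $(1,fg)$.

\begin{lem}\label{lem-surgery}
If $\partial X$ has an orbit of type $(f,g)$, then there is a circle manifold $X'$ whose boundary has an orbit of type $(f+g,g)$, and
\begin{align*}
\rho(X')&=\rho(X)-\frac1{fg}+\frac1{(f+g)g}\,,\\
\eta(X')&=\eta(X)-\coth(ft)\coth(gt)+\coth((f+g)t)\coth(gt).
\end{align*}
\end{lem}

\begin{proof}
Use the coordinates $w_1$ and $w'=w_1w_2$ on the solid torus. In these the action has weights $(f,f+g)$. Attach a handle $D^2\times D^2$ with coordinates $(w_1,w')$ and the same linear action, and call the result $X'$. The curve $w'=1$ has linking number $-1$ with the core, so the framing is $-1$. Hence $\partial X'$ is a homology sphere and $\sign(X')=\sign(X)-1$.

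The orientation of $X$ extends to the handle as the opposite of the complex orientation. So there is one new fixed point, with weights $(f,-f-g)$. Thus
\[ \rho(X')=\rho(X)-\frac1{f(f+g)},\qquad \eta(X')=\eta(X)-\coth(ft)\coth((f+g)t)+1 . \]
These are the stated formulas, by the identity
\[ \coth(x+y)\,(\coth x+\coth y)=\coth x\coth y+1 . \]

The new solid torus $D^2\times S^1$ in $\partial X'$ has oriented coordinates $(w',\bar w_1w')$, in which the weights are $(f+g,g)$. The curve $\bar w_1w'=1$ on its boundary is the old longitude $w_2=1$, which is nullhomologous in the unchanged exterior. So the new core has type $(f+g,g)$.
\end{proof}

For a sequence $a=(a_1,\dots,a_l)$ write $A_0=1$ and $A_i=a_1\cdots a_i$. Call $a$ \emph{admissible} if each $a_i$ is a positive integer with $a_i\equiv1\pmod{A_{i-1}}$.

\begin{cor}\label{cor-seifert}
For admissible $a$ there is a circle manifold $X_a$ with $\rho(X_a)=1/A_l$ and
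\begin{equation}\label{eqn-eta}
\eta(X_a)=\coth^2t+\sum_{i=1}^l\coth(A_{i-1}t)\,\big(\coth(a_it)-\coth t\big).
\end{equation}
\end{cor}

\begin{proof}
We show by induction on $l$ that there is such an $X_a$ whose boundary has an orbit of type $(1,A_l)$. For $l=0$ take $D^4$ with weights $(1,1)$. For the induction step write $a_l=1+\nu A_{l-1}$. Apply lemma~\ref{lem-surgery} $\nu$ times, starting with an orbit of type $(1,A_{l-1})$ and always continuing with the new orbit. The changes in $\rho$ and $\eta$ telescope to the stated values. The last orbit has type $(a_l,A_{l-1})$, so the orbits near it have type $(1,A_l)$.
\end{proof}

Write $\xi_a$ for the bundle which proposition~\ref{prop-local} associates with $X_a$.

\subsection{Independence}

\begin{proof}[Proof of theorem~\ref{thm-main}]
Let $\Xi(e,\sL_1,\dots,\sL_r)$ be a homogeneous polynomial of cohomological degree $2N>0$. Then $N\ge2$, and we may take $r=\lfloor N/2\rfloor$. Suppose that $\Xi$ vanishes on
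\[ \zeta_a=\xi_a\oplus E_\CC^{\oplus(n-2)} \]
for every admissible $a$ of length $2r$. We show that $\Xi=0$.

We have $e(\zeta_a)=A_{2r}t^n$ and $\sL_k(\zeta_a)=\ell_k(a)t^{2k}$, where $\ell_k(a)$ is the coefficient of $t^{2k}$ in
\begin{equation}\label{eqn-series}
\beta(t)^{n-2}\cdot A_{2r}\,t^2\,\eta(X_a).
\end{equation}
By \eqref{eqn-eta}, each $\ell_k(a)$ is a polynomial in $a_1,\dots,a_{2r}$. Our assumption says that the polynomial
\[ \Xi\big(A_{2r},\ell_1(a),\dots,\ell_r(a)\big) \]
vanishes on all admissible sequences. Every admissible sequence has infinitely many admissible extensions by one term. Removing one variable at a time, starting with the last, we conclude that this polynomial is identically zero.

We may therefore substitute
\[ a=(c_1,c_1^{-1},c_2,c_2^{-1},\dots,c_r,c_r^{-1}) \]
for indeterminates $c_j$. Then $A_{2j-1}=c_j$ and $A_{2j}=1$. The terms $i=2j-1$ and $i=2j$ in \eqref{eqn-eta} add up to $\coth(c_jt)\coth(t/c_j)-\coth^2t$. So \eqref{eqn-series} becomes
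\[ \beta(t)^{n-2}\Big(\sum_{j=1}^r\beta(c_jt)\,\beta(t/c_j)-(r-1)\,\beta(t)^2\Big). \]
The coefficient of $t^{2k}$ in $\beta(ct)\beta(t/c)$ is $\sum_{i=0}^k\beta_i\beta_{k-i}\,c^{2(2i-k)}$. For $k\ge1$ this is a polynomial of degree $k$ in $c^2+c^{-2}$, with leading coefficient $\beta_k$. Put $y_j=c_j^2+c_j^{-2}$ and $\sigma_k=\sum_jy_j^k$. It follows that after the substitution
\[ \ell_k=\beta_k\,\sigma_k+\big(\text{a rational linear combination of }1,\sigma_1,\dots,\sigma_{k-1}\big). \]
The power sums $\sigma_1,\dots,\sigma_r$ are algebraically independent and $\beta_k\ne0$. So $\ell_1,\dots,\ell_r$ are algebraically independent. Since $\Xi(1,\ell_1,\dots,\ell_r)=0$, the polynomial $\Xi(1,\sL_1,\dots,\sL_r)$ is zero. As $\Xi$ is homogeneous, $\Xi=0$.
\end{proof}

\subsection{Closed fibers}
We use the following theorem of Ebert \cite{Eb}, which for $n=1$ is due to Miller and Morita.
\begin{itemize}
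\item[(T5)] Let $n\ge1$. For every nonzero $c\in H^j(B\SOr(2n))$ with $j>2n$, there is a smooth bundle $\pi$ of closed oriented $2n$-manifolds with $\pi_!\,c(T^v)\ne0$.
\end{itemize}

\begin{lem}\label{lem-kappa}
Let $n\ge2$ and $4k>2n$. For every nonzero $c\in H^{4k}(B\TOP)$ there is a bundle $\pi$ of closed oriented topological $2n$-manifolds with $\pi_!\,c(T^v)\ne0$.
\end{lem}

\begin{proof}
By (T5) we may assume that $c$ restricts to zero on $B\SOr(2n)$. We use induction on $n$.

For $n=2$, the proof of theorem~\ref{thm-main} gives an admissible $a$ with $c(\xi_a)\ne0$ in $H^{4k}(\CP^{2k})$. In \eqref{eqn-kappa} the terms belonging to the fixed points vanish, because the $E_{T_xX}$ are vector bundles of rank $4$. So $\pi_!\,c(T^v)=-c(\xi_a)/e(\xi_a)\ne0$.

For $n\ge3$ write $c=\sum_\mu c_\mu s_\mu$, where $\mu$ runs over the partitions of $k$ and $s_\mu$ is the monomial symmetric function in the squares of the formal roots \cite[\S16]{MS}. Since $c$ vanishes on $B\SOr(2n)$, only partitions with more than $n$ parts occur. For $j\ge1$ put $c^{(j)}=\sum_\mu c_{\mu\cup(j)}s_\mu$, summed over the partitions of $k-j$. Some $c^{(j)}$ is nonzero, and then its degree is at least $4n$. Fix such a $j$.

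By induction there is a bundle $\pi'$ of fiber dimension $2n-2$, with vertical tangent bundle $T'$, such that $\pi'_!\,c^{(j)}(T')\ne0$. By (T5) there is a surface bundle $\pi''$ whose vertical Euler class $e$ has $\pi''_!(e^{2j})\ne0$. For the product bundle $\pi=\pi'\times\pi''$ we get
\[ \pi_!\,c(T^v)=\sum_{i\ge1}\pi'_!\,c^{(i)}(T')\times\pi''_!(e^{2i}). \]
The terms lie in different K\"unneth summands, and the term $i=j$ is nonzero.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-geom}]
Consider the functionals $c\mapsto\langle\pi_!\,c(T^v),x\rangle$, where $\pi$ is a bundle of closed oriented topological $2n$-manifolds and $x$ is a rational homology class of degree $4k-2n$ in its base. By lemma~\ref{lem-kappa} they span the dual of the finite-dimensional space $H^{4k}(B\TOP)$.

Rational homology is rational framed bordism. So a positive multiple of $x$ is represented by a closed stably parallelized manifold $M$. For the pullback $E\to M$, the bundles $TE$ and $T^v$ are stably isomorphic, and the functional becomes $c\mapsto\langle c(TE),[E]\rangle$. Using disjoint unions and changes of orientation of $M$ we can realize a positive multiple of $\lambda$.

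The fibers over different components of $M$ may still differ. To make them agree, add to each component the trivial bundles whose fibers are those of the other components. This changes no Pontryagin number, since $\dim M>0$. For the last sentence of the theorem, take $\lambda$ to vanish on decomposables, with $\lambda(\sL_k)=1$.
\end{proof}

\subsection{Further remarks}

\begin{rem}\label{rem-237}
The sequence $a=(2,3,7)$ is admissible. Proposition~\ref{prop-local} and \eqref{eqn-eta} give $e(\xi_a)=42\,t^2$ and
\begin{align*}
\sL(\xi_a)&=7\beta(2t)\beta(3t)+\beta(6t)\beta(7t)-7\beta(6t)\beta(t)\\
&=1-\tfrac{83}{3}\,t^2+\tfrac{13523}{45}\,t^4-\tfrac{1320730}{945}\,t^6+\cdots .
\end{align*}
Now $3\sL_1=p_1$, $45\sL_2=7p_2-p_1^2$ and $945\sL_3=62p_3-13p_1p_2+2p_1^3$. Solving for the $p_j$ gives example~\ref{expl-237}.
\end{rem}

\begin{rem}
We do not claim that the circle action on $\partial X$ extends over a contractible manifold. Only the associated bundles over the spaces $\CP^N$ are filled, one $N$ at a time. The formulas of proposition~\ref{prop-local} hold for every choice of filling.
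\end{rem}

\section{Rational homotopy groups}\label{sec-homotopy}

\subsection{A Euclidean bundle on the 8-sphere}
The classes found in \cite{Weiss} and \cite{KK1} are detected on spheres. This does not follow from algebraic independence in general, but it does in the first interesting degree.

\begin{prop}\label{prop-S8}
There is a bundle with fiber $\RR^4$ over $S^8$ whose class $p_2$ is nonzero.
\end{prop}

\begin{proof}
The map $\TOP(4)/\Or(4)\to\TOP/\Or$ is $5$-connected \cite[Thm.~8.7A]{FQ}. In degrees $\le4$, the only nontrivial homotopy group of $\TOP/\Or$ is $\pi_3=\ZZ/2$; see \cite{KS}. Hence $B\STOP(4)$ is simply connected, and $B\SOr(4)\to B\STOP(4)$ induces isomorphisms on $\pi_i\otimes\QQ$ for $i\le4$. It follows that the homotopy fiber $F$ of
\[ (e,p_1)\colon B\STOP(4)_\QQ\longrightarrow K(\QQ^2,4) \]
is $4$-connected. By the Serre spectral sequence, the kernel of $H^8(B\STOP(4))\to H^8(F)$ is spanned by $e^2$, $ep_1$ and $p_1^2$. By theorem~\ref{thm-main} it does not contain $p_2$. Since $F$ is a $4$-connected rational space, the Hurewicz map $\pi_8F\to H_8(F;\QQ)$ is onto. So $p_2$ is nonzero on $\pi_8F$, and therefore on $\pi_8(B\STOP(4))$.
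\end{proof}

\subsection{What remains open}
For $m=4,5$ and $k\ge3$, we have not been able to decide whether $p_k$ is nonzero on $\pi_{4k}(B\TOP(m))$, as it is for $m\ge6$ by \cite{KK1}. The bundles $\xi_a$ have nonzero Euler class and live on projective spaces, and the argument of proposition~\ref{prop-S8} would need control of homotopy groups of $B\TOP(m)$ in higher degrees. For nonvanishing and algebraic independence in rational cohomology, corollary~\ref{cor-main} gives the complete answer.

\end{document}
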